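\documentclass{article}
\usepackage[totalwidth=420pt,totalheight=625pt]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\sat}{\text{\normalfont sat}}
\newcommand{\ex}{\text{\normalfont ex}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Exp}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\GS}{\text{\normalfont\scshape Gap-$r$-Sat}}
\newcommand{\GL}{\text{\normalfont\scshape Gap-Lin2}}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{MAX-$r$-SAT Is Hard beyond $\sqrt m$ above the Tight Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that for every fixed $r\ge 3$ and $\delta,\ep>0$ it is NP-hard to distinguish multisets of $m$ clauses of size $r$ in which $(1-\delta)m$ clauses can be satisfied from those in which at most $(1-2^{-r})m+m^{1/2+\ep}$ can. The exponent $1/2$ is best possible, by algorithms of H{\aa}stad and Venkatesh and of Alon, Gutin, Kim, Szeider and Yeo. This determines the exponent of the second-order term in H{\aa}stad's inapproximability theorem, where no polynomially small error was known. It also closes the gap left by H{\aa}stad and Venkatesh (Random Structures Algorithms, 25, 2004) for approximating the advantage over a random assignment.

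For $r\ge 5$ the result holds with $\delta=0$, so the optimal approximation ratio of \textsc{Max-$r$-Sat} is $1-2^{-r}+m^{-1/2+o(1)}$. For $r=3$ the situation is different: we give a randomized algorithm that satisfies $7m/8+\Omega(m^{2/3}/\log m)$ clauses of any satisfiable formula.

We also characterize the Boolean Constraint Satisfaction Problems with negations for which the square-root algorithm is optimal, and we show that almost all predicates are approximation resistant with polynomially small error.
\end{abstract}

\section{Introduction}\label{sec:intro}

In \textsc{Max-$r$-Sat} we are given $m$ clauses with exactly $r$ literals each, and we wish to satisfy as many of them as we can. A random assignment satisfies $(1-2^{-r})m$ clauses on average. H{\aa}stad~\cite{Has01} proved that for $r\ge3$ and constant $\ep>0$ it is NP-hard to exceed this bound by $\ep m$, even if the formula is satisfiable.

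The bound can nevertheless be exceeded by a smaller amount. Alon, Gutin, Kim, Szeider and Yeo~\cite{AGKSY} showed that exceeding it by $k$ is fixed-parameter tractable. The polynomial-time part of their algorithm gains $\Omega(\sqrt k)$ clauses over the average whenever a gain of $k$ is possible. In particular it gains $\Omega(\sqrt m)$ clauses on an almost satisfiable formula. This leaves open how much can be gained in polynomial time. To our knowledge, even a gain of $m^{0.99}$ had not been shown to be NP-hard.

In this paper we show that $\sqrt m$ is the answer. For every $r\ge3$ and $\delta,\ep>0$, it is NP-hard to satisfy more than
\[
(1-2^{-r})m+m^{1/2+\ep}
\]
clauses of a formula in which $(1-\delta)m$ clauses can be satisfied (Theorem~\ref{thm:main}). The same holds, with $m/2$ in place of $(1-2^{-r})m$, for linear equations over $\mathbb F_2$ with at most three variables each. Consequently the largest possible gain is NP-hard to approximate within a factor $m^{1/2-\ep}$.

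The usual route to a smaller error in H{\aa}stad's theorem is a PCP with smaller error. We use only his theorem with constant error. If a variable is replaced by $L$ copies, then the mean of the copies is a number in $[-1,1]$. Constraints asking the copies to differ subtract the square of this mean from the objective, up to an error $O(1/L)$. We arrange that on \textsc{No}-instances a small proportion of such constraints outweighs everything that can be gained from the original ones. Only the error $O(1/L)$ remains, and $L$ can be any polynomial. For this to work, the gain must be small relative to the squared norm of the vector of means, however small that norm is. Section~\ref{sec:pad} gives a general lemma that provides such a bound, and Section~\ref{sec:main} contains the reduction.

In Section~\ref{sec:satisfiable} we turn to satisfiable formulas. For $r\ge5$ we construct a five-query test and obtain the same hardness with $\delta=0$ (Theorem~\ref{thm:five}). For $r=3$ we show that one can gain $\Omega(m^{2/3}/\log m)$ clauses (Theorem~\ref{thm:three}). Thus satisfiable and almost satisfiable $3$-CNF formulas have different second-order terms.

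Section~\ref{sec:csp} deals with Boolean Constraint Satisfaction Problems in which variables may be negated. We prove that the square-root algorithm has the optimal exponent precisely when the Fourier expansions of the constraints contain both a nonconstant term of even degree and a term of degree at least three (Theorem~\ref{thm:dich}). We also obtain approximation resistance with polynomially small error for almost all predicates (Theorem~\ref{thm:most}). Section~\ref{sec:disc} describes what remains open.

\paragraph{Related Work}
The parameterization of \textsc{Max-$r$-Sat} above $(1-2^{-r})m$ was proposed by Mahajan, Raman and Sikdar~\cite{MRS}. The kernel of~\cite{AGKSY} was later improved to a linear number of variables~\cite{KW,CFG}.

Approximation of the advantage over a random assignment was introduced by H{\aa}stad and Venkatesh~\cite{HV}. For linear equations with at most $r$ variables they gave an $O(\sqrt m)$-approximation, and for $r\ge3$ they excluded the factor $2^{(\log m)^{1-\ep}}$ unless NP has quasi-polynomial algorithms. Better algorithms exist for equations with two variables~\cite{CW} and with exactly three variables~\cite{KN}.

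Moshkovitz and Raz~\cite{MR} proved NP-hardness with subconstant error in H{\aa}stad's theorem, and Dinur and Steurer~\cite{DS} reduced the error of the underlying label cover problem to any fixed power of $1/\log n$. For linear equations, Khot and Ponnuswami~\cite{KP} obtained error $2^{-\Omega(\sqrt{\log n})}$ under quasi-polynomial reductions. PCPs with polynomially small error are the subject of the Sliding Scale and Projection Games Conjectures~\cite{BGLR,Mos15}. We neither use nor prove these conjectures.

Several of our ingredients have precedents. Copying variables is a standard device, see, e.g., Trevisan~\cite{Tre}. Subtracting a multiple of the squared norm appears in lower bounds for quadratic programming~\cite{ABHKS,KO}. Hiding a question among random ones goes back to Feige and Kilian~\cite{FK}, and is related to fortification~\cite{Mos14}. Passing from bounded test vectors to a spectral bound is in the spirit of Bilu and Linial~\cite{BL}.

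\section{Preliminaries}\label{sec:prelim}

Boolean variables take values in $\{-1,1\}$, with $1$ meaning true. An \emph{instance} $F$ is a multiset of $m$ constraints on $n$ variables, and each constraint acts on distinct variables. In an \emph{$r$-CNF formula} every constraint is a clause with exactly $r$ literals. We write linear equations over $\mathbb F_2$ multiplicatively, as $\prod_{i\in I}x_i=\sigma$ with $\sigma\in\{-1,1\}$.

Let $\sat(F)$ be the largest number of constraints that can be satisfied together. The \emph{excess} of an assignment is the number of constraints it satisfies minus the average of this number over all assignments, and $\ex(F)$ is the largest excess. We study the following promise problem.

\begin{center}
\fbox{~\begin{minipage}{11cm}
$\GS(\delta,\ep)$

\smallskip
\emph{Instance:} An $r$-CNF formula $F$ with $m$ clauses.

\smallskip
\textsc{Yes}: $\sat(F)\ge(1-\delta)m$.

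\smallskip
\textsc{No}: $\ex(F)\le m^{1/2+\ep}$.
\smallskip
\end{minipage}~}
\end{center}

\noindent
The problem $\GL_D(\delta,\ep)$ is defined in the same way for systems of linear equations in which the number of variables of each equation belongs to the set $D$. Throughout, $r,\delta,\ep$ are constants, and we may assume $\delta,\ep<1$.

The value of a multilinear polynomial at a point $z\in[-1,1]^n$ is its expectation on independent signs with means $z_i$. Hence its extreme values on $[-1,1]^n$ are attained on $\{-1,1\}^n$, and conditional expectations round any $z$ in polynomial time to an assignment whose value is at least as large. For a function $P$ on $\{-1,1\}^r$ we write $P(x)=\sum_S\widehat P(S)\prod_{i\in S}x_i$.

Our reductions in Sections~\ref{sec:main} and~\ref{sec:even} start from H{\aa}stad's theorem.

\begin{lemma}[\cite{Has01}]\label{lem:hastad}
For every $\eta>0$ it is NP-hard to distinguish systems of linear equations, with exactly three variables each, in which a $1-\eta$ fraction can be satisfied from those in which at most a $1/2+\eta$ fraction can.
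\end{lemma}

The algorithm that we will prove optimal rests on the following facts.

\begin{lemma}[{\cite[Section 4]{AGKSY}}]\label{lem:moment}
Let $X=\sum_Ic_I\prod_{i\in I}x_i$ have degree at most $r$, and put $\|X\|_2=(\sum_Ic_I^2)^{1/2}$. If the $x_i$ are uniform and $4r$-wise independent, then $\Exp|X|\ge3^{-r}\|X\|_2$. If $c_\emptyset=0$, then an assignment with $X\ge\|X\|_2/(2\cdot3^r)$ can be found in polynomial time.
\end{lemma}

\begin{corollary}\label{cor:alg}
If every constraint of $F$ has at most $r$ variables, then an assignment of excess $\Omega(\sqrt{\ex(F)})$ can be found in polynomial time.
\end{corollary}
\begin{proof}
Let $X$ be $2^r$ times the excess. It has integer coefficients and no constant term, so $\|X\|_2^2\ge\sum_I|c_I|\ge2^r\ex(F)$. Apply Lemma~\ref{lem:moment}.
\end{proof}

\section{Padding}\label{sec:pad}

In this section we show how to turn a bound that holds for bounded vectors into a bound that is proportional to their Euclidean norms.

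Let $\Omega$ be a finite set with the uniform distribution, and let $i:\Omega\to I$ and $j:\Omega\to J$ be random variables. We call $w:\Omega\to[-1,1]$ \emph{$\eta$-small} if
\[
|\Exp(w\,a_ib_j)|\le\eta\qquad\text{for all }a\in[-1,1]^I,\ b\in[-1,1]^J.
\]
Fix an integer $t$. A \emph{pad} $\omega$ consists of a uniformly random position in $\{1,\dots,t\}$ and $t-1$ independent copies of $j$ that fill the other positions. We call these copies the \emph{entries} of the pad. The pad is independent of the point of $\Omega$. Let $j*\omega\in J^t$ be the tuple obtained by inserting $j$ at the free position. For $a\in\R^I$ and $b\in\R^{J^t}$ put
\[
\|a\|^2=\Exp(a_i^2),\qquad\|b\|^2=\Exp(b_{j*\omega}^2).
\]
A point of $\Omega$ together with a pad can be generated by a uniform choice among $t|\Omega|^t$ possibilities.

\begin{lemma}\label{lem:pad}
For every $\theta>0$ there are $t$ and $\eta>0$, depending only on $\theta$, with the following property. If $w_\omega$ is an $\eta$-small function for every pad $\omega$, then
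\[
|\Exp(w_\omega\,a_i\,b_{j*\omega})|\le\theta\,\|a\|\,\|b\|\qquad\text{for all }a\in\R^I,\ b\in\R^{J^t}.
\]
\end{lemma}
\begin{proof}
Let $K=\lceil5/\theta\rceil$, $t=K^2$ and $\eta=K^{-3}$. Write $\bj=j*\omega=(j_1,\dots,j_t)$. The coordinates of $\bj$ are independent, and $\bj$ is independent of the free position. Hence for $\varphi\in\R^I$,
\[
\Exp(\varphi_i\mid\bj)=\frac1t\sum_{p=1}^t g(j_p),\qquad\text{where }g(y)=\Exp(\varphi_i\mid j=y).
\]
This random variable has variance at most $\|\varphi\|^2/t$. By the Cauchy--Schwarz inequality, for every $\psi\in\R^{J^t}$,
\begin{equation}\label{eq:mix}
\Exp(\varphi_i\psi_{\bj})\le\Exp(\varphi_i)\,\Exp(\psi_{\bj})+\|\varphi\|\,\|\psi\|/K.
\end{equation}

We may assume $\|a\|=\|b\|=1$. Write $a=a'+a''$, where $a'$ keeps the coordinates of absolute value at most $K$ and $a''$ keeps the others. Split $b=b'+b''$ in the same way. Then $\Exp|a''_i|\le1/K$ and $\Exp|b''_{\bj}|\le1/K$. By (\ref{eq:mix}),
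\[
\Exp|a''_ib_{\bj}|\le2/K\qquad\text{and}\qquad\Exp|a'_ib''_{\bj}|\le2/K.
\]
For a fixed pad, $b'_{j*\omega}$ is a function of $j$ that is bounded by $K$. Hence $|\Exp(w_\omega a'_ib'_{\bj})|\le K^2\eta=1/K$. Since $a_ib_{\bj}=a'_ib'_{\bj}+a''_ib_{\bj}+a'_ib''_{\bj}$, the total is at most $5/K\le\theta$.
\end{proof}

\section{MAX-$r$-SAT}\label{sec:main}

We first prove the main result for linear equations, and then translate equations into clauses. Fix $\delta>0$, and let $R=\lceil2/\delta\rceil$.

\subsection{A Cubic Form}

\begin{lemma}\label{lem:cubic}
Consider systems of equations of the form $abc=\sigma$, where the three variables come from three disjoint sets. For real vectors $a,b,c$ indexed by these sets, let $Q(a,b,c)$, $\|a\|^2$ and $\|b\|^2$ be the averages over the equations of $\sigma abc$, $a^2$ and $b^2$, respectively. It is NP-hard to distinguish between the following cases.
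\begin{enumerate}
\item[\rm(i)] Some assignment satisfies a $1-\delta/2$ fraction of the equations.
\item[\rm(ii)] $|Q(a,b,c)|\le\|a\|\,\|b\|/R$ for all real vectors $a,b$ and all Boolean vectors $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $t$ and $\eta$ from Lemma~\ref{lem:pad} with $\theta=1/R$. Take a system from Lemma~\ref{lem:hastad} with error $\eta'=\min\{\eta/9,\delta/2\}$. Let $\Omega$ list its equations $z_iz_jz_k=\sigma$, each in all six orders of its variables. For each of the $t|\Omega|^t$ choices of a point of $\Omega$ and a pad, introduce the equation
\[
a_i\;b_{j*\omega}\;c_{k,\omega}=\sigma.
\]

Suppose $z$ satisfies a $1-\eta'$ fraction of the original equations. Let $z_\omega$ be the product of the values of $z$ on the entries of $\omega$. Put $a_i=z_i$, $b_{(j_1,\dots,j_t)}=z_{j_1}\cdots z_{j_t}$ and $c_{k,\omega}=z_kz_\omega$. Then $a_ib_{j*\omega}c_{k,\omega}=z_iz_jz_k$, which gives (i).

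Suppose at most a $1/2+\eta'$ fraction can be satisfied. The polynomial $q(z)=\Exp(\sigma z_iz_jz_k)$ is multilinear and odd, so $|q|\le2\eta'$ on the solid cube. Since $\Omega$ contains all orders, the polarization identity gives
\[
\Exp(\sigma x_iy_jz_k)=\frac1{48}\sum_{s\in\{-1,1\}^3}s_1s_2s_3\,q(s_1x+s_2y+s_3z).
\]
For $x,y,z$ in the solid cube this is at most $8\cdot27\cdot2\eta'/48=9\eta'\le\eta$ in absolute value. Thus $w_\omega=\sigma c_{k,\omega}$ is $\eta$-small for every $\omega$ and every Boolean $c$. Lemma~\ref{lem:pad} gives (ii).
\end{proof}

\subsection{Copies of the Variables}\label{sec:copies}

Take a system of $M$ equations as in Lemma~\ref{lem:cubic}, and an integer $L\ge2$. Replace every variable $x$ of the first two sets by $L$ copies $x^1,\dots,x^L$. The variables of the third set are not copied. Form a system $F_L$ by including, for each equation $abc=\sigma$,
\begin{itemize}
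\item the equations $a^pb^qc=\sigma$ for $1\le p,q\le L$, each taken $R$ times;
\item the equations $a^pa^q=-1$ and $b^pb^q=-1$ for $1\le p<q\le L$.
\end{itemize}
The number of equations is $m=M(RL^2+L(L-1))$.

\begin{lemma}\label{lem:copies}
In case {\rm(i)} of Lemma~\ref{lem:cubic} we have $\sat(F_L)\ge(1-\delta)m$. In case {\rm(ii)} we have $\ex(F_L)\le ML/2$.
\end{lemma}
\begin{proof}
In case (i), give every copy the value of its variable. At most $(\delta/2)MRL^2+ML^2\le\delta m$ equations fail.

In case (ii), fix any assignment, and let $X$ be the number of satisfied equations minus the number of failed ones. This is twice the excess. Write $\bar x$ for the mean of the copies of $x$. We have
\[
\sum_{p,q}a^pb^q=L^2\bar a\bar b\qquad\text{and}\qquad\sum_{p<q}x^px^q=\frac{L^2\bar x^2-L}2.
\]
Therefore
\[
X=ML^2\Big(R\,Q(\bar a,\bar b,c)-\frac{\|\bar a\|^2+\|\bar b\|^2}2\Big)+ML.
\]
By (ii), $R\,Q(\bar a,\bar b,c)\le\|\bar a\|\,\|\bar b\|$, so the bracket is not positive.
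\end{proof}

\subsection{The Main Result for General $r$}

\begin{theorem}\label{thm:main}
For all $r\ge3$ and $\delta,\ep>0$, the problems $\GS(\delta,\ep)$ and $\GL_{\{2,3\}}(\delta,\ep)$ are NP-hard. This remains true if the \textsc{No}-instances are also required to satisfy $\ex(F)\le n^{-1+\ep}m$.
\end{theorem}
\begin{proof}
Repeating all equations if necessary, assume $M\ge r$. Let $L=(4M)^{\lceil1/\ep\rceil}$. Then $F_L$ has polynomial size and $m\ge ML^2$. In case (ii), Lemma~\ref{lem:copies} gives
\[
\ex(F_L)\le ML\le L^{1+\ep}\le m^{1/2+\ep}.
\]
Even with $r$ further variables we have $n\le2ML+M+r\le L^{1+\ep}$. Hence $\ex(F_L)/m\le1/L\le n^{-1+\ep}$. This proves the statement for equations.

To obtain clauses we use the translation from~\cite{AGKSY}. Extend the variable set of each equation to size $r$, using variables from a fixed set of $r$ new ones. Exactly $2^{r-1}$ assignments to this set violate the equation. For each of them take the clause that is falsified by that assignment alone. The resulting formula has $m'=2^{r-1}m$ clauses, and every assignment falsifies as many clauses as it violates equations. Hence every assignment has the same excess as before, and the required bounds hold with $m'$ in place of $m$.
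\end{proof}

By Corollary~\ref{cor:alg}, if $\delta<2^{-r}$ then excess $\Omega(\sqrt m)$ can be found on every \textsc{Yes}-instance. Thus the exponent $1/2$ cannot be lowered. Also, $\ex(F)=\Omega(m)$ on these instances, while $\ex(F)\le m$ always. We obtain the following.

\begin{corollary}\label{cor:adv}
Let $r\ge3$ and $\ep>0$. For \textsc{Max-$r$-Sat}, and for linear equations with at most $r$ variables, $\ex(F)$ can be approximated in polynomial time within a factor $O(\sqrt m)$, and it is NP-hard to approximate within a factor $m^{1/2-\ep}$.
\end{corollary}

\section{Satisfiable Formulas}\label{sec:satisfiable}

In Section~\ref{sec:copies} the intended assignment violates all equations $x^px^q=-1$. To obtain satisfiable formulas, we will impose these equations only after an inconsistency has been detected.

\subsection{Clauses of Size at Least Five}

\begin{theorem}\label{thm:five}
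For all $r\ge5$ and $\ep>0$, the problem $\GS(0,\ep)$ is NP-hard.
\end{theorem}

The proof uses long codes and their Fourier analysis as in~\cite{Has01}, and an adaptive first query as in Guruswami, Lewin, Sudan and Trevisan~\cite{GLST}.

A \emph{label cover} instance consists of a bipartite multigraph $(U,V,E)$, label sets $\Sigma$ for $U$ and $\Sigma'$ for $V$, and a map $\pi_e:\Sigma'\to\Sigma$ for each edge $e$. Labels $x_u$ and $y_v$ satisfy $e=uv$ if $\pi_e(y_v)=x_u$. The instance is \emph{$\gamma$-smooth} if for every $v\in V$ and all distinct $y,y'\in\Sigma'$, at most a $\gamma$ fraction of the edges $e$ at $v$ have $\pi_e(y)=\pi_e(y')$.

\begin{lemma}[Khot~\cite{Khot}]\label{lem:smooth}
For every $\gamma>0$ there are $\Sigma,\Sigma'$ for which it is NP-hard to distinguish $\gamma$-smooth instances in which all edges can be satisfied from those in which at most a $\gamma$ fraction can.
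\end{lemma}

Take $t$ and $\eta$ from Lemma~\ref{lem:pad} with $\theta=1/5$. Choose an integer $K$, and then $0<\gamma\le1/25$, so that
\begin{equation}\label{eq:par}
2^{1-K}+K^2\gamma+\sqrt{K\gamma}\le\eta.
\end{equation}
Take an instance from Lemma~\ref{lem:smooth}. Let $\Omega$ consist of all triples $(e,f,g)$ with $e=uv\in E$, $f\in\{-1,1\}^\Sigma$ and $g\in\{-1,1\}^{\Sigma'}$. Put $i=(u,f)$ and $j=(v,g)$, and define pads as in Section~\ref{sec:pad}.

We use $L$ copies of each of the variables $a_i$ and $b_{\bj}$. We also use variables $G_u(h)$ for $h\in\{-1,1\}^\Sigma$ and $C_{v,\omega}(g)$ for $g\in\{-1,1\}^{\Sigma'}$, which are not copied. The tables $C_{v,\omega}$ are \emph{folded}: there is one variable for each pair $\{g,-g\}$, and $C_{v,\omega}(-g)$ denotes the negation of $C_{v,\omega}(g)$. Consider the following test.

\begin{enumerate}
\item Choose $(e,f,g)\in\Omega$, a pad $\omega$, a vector $h\in\{-1,1\}^\Sigma$ and an ordered pair $p\ne q$ in $\{1,\dots,L\}$, all at random. Read $G_u(h)$, and put $T=\{y\in\Sigma':h(\pi_e(y))=G_u(h)\}$.
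\item Choose $g_1,g_2\in\{-1,1\}^{\Sigma'}$ with $g_1(y)=g_2(y)=g(y)f(\pi_e(y))$ for $y\in T$, and with independent uniform values outside $T$. Read $C_{v,\omega}(g_1)$ and $C_{v,\omega}(g_2)$.
\item If the two values are equal, accept if and only if $a_i^p\,b_{j*\omega}^q=C_{v,\omega}(g_1)$.
\item If they differ, use fresh randomness to choose a variable $x$, distributed as $a_i$ or as $b_{j*\omega}$ with probability $1/2$ each. Accept if and only if $x^px^q=-1$.
\end{enumerate}

\begin{lemma}\label{lem:complete}
If all edges can be satisfied, then some assignment is always accepted.
\end{lemma}
\begin{proof}
Let $x_u,y_v$ be a satisfying labeling. Put $z_{(v,g)}=g(y_v)$, and let $z_\omega$ be the product of $z$ over the entries of $\omega$. Put
\[
G_u(h)=h(x_u),\quad C_{v,\omega}(g)=g(y_v)z_\omega,\quad a_{(u,f)}=f(x_u),\quad b_{(j_1,\dots,j_t)}=z_{j_1}\cdots z_{j_t},
\]
and give every copy the value of its variable. Then $y_v\in T$, so both values read in Step~2 equal $g(y_v)f(x_u)z_\omega=a_ib_{j*\omega}$.
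\end{proof}

\begin{lemma}\label{lem:sound}
If at most a $\gamma$ fraction of the edges can be satisfied, then every assignment is accepted with probability at most $1/2+1/L$.
\end{lemma}
\begin{proof}
Fix an assignment and, for the moment, a pad $\omega$. Write $C_v=C_{v,\omega}$. We have $\sum_\beta\widehat C_v(\beta)^2=1$, and by folding only sets $\beta\subseteq\Sigma'$ of odd size contribute. For such a set let $\tau_e(\beta)=\Prob_h(\beta\subseteq T)$. The event $\beta\subseteq T$ requires $h$ to be constant on $\pi_e(\beta)$. Thus
\begin{equation}\label{eq:tau}
\tau_e(\beta)\le2^{1-|\pi_e(\beta)|},\qquad\text{and}\qquad
\tau_e(\beta)=\frac{1+\widehat G_u(\pi_e(\beta))}2\ \text{ if }|\pi_e(\beta)|=1.
\end{equation}

We first show that Step~4 is reached with probability at least $1/5$. By Fourier expansion and (\ref{eq:tau}),
\begin{align*}
\Exp\big(C_v(g_1)C_v(g_2)\big)&=\Exp_e\sum_\beta\widehat C_v(\beta)^2\tau_e(\beta)\\
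&\le\frac12+\frac12\Big(\Exp_e\sum_{|\pi_e(\beta)|=1}\widehat C_v(\beta)^2\,\widehat G_u(\pi_e(\beta))^2\Big)^{1/2}.
\end{align*}
Label $v$ by choosing $\beta$ with probability $\widehat C_v(\beta)^2$ and taking a random element of $\beta$. Give $u$ each label $x$ with probability at least $\widehat G_u(\{x\})^2$. The expected fraction of satisfied edges is at least the quantity under the square root, which is therefore at most $\gamma$. So the right-hand side is at most $3/5$, and the two values differ with probability at least $1/5$.

Next define $w_\omega(e,f,g)=\Exp(C_v(g_1)\mid e,f,g)$. We claim that $w_\omega$ is $\eta$-small. Let $A_u$ and $B_v$ be arbitrary functions of $f$ and $g$, respectively, with values in $[-1,1]$. Let $\pi_e^\oplus(\beta)$ be the set of labels with an odd number of preimages in $\beta$. It is nonempty when $|\beta|$ is odd. Then
\[
\Exp\big(w_\omega A_u(f)B_v(g)\big)=\Exp_e\sum_\beta\widehat A_u(\pi_e^\oplus(\beta))\,\widehat B_v(\beta)\,\widehat C_v(\beta)\,\tau_e(\beta).
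\]
If $|\beta|>K$, then by smoothness $\pi_e$ is injective on $K$ fixed elements of $\beta$ for all but a $K^2\gamma$ fraction of the edges at $v$. Since $\sum_\beta|\widehat B_v(\beta)\widehat C_v(\beta)|\le1$, these sets contribute at most $2^{1-K}+K^2\gamma$ in absolute value. By the Cauchy--Schwarz inequality the other sets contribute at most
\[
\Big(\Exp_e\sum_{|\beta|\le K}\widehat A_u(\pi_e^\oplus(\beta))^2\,\widehat C_v(\beta)^2\Big)^{1/2}\le\sqrt{K\gamma}.
\]
To see the last inequality, label $v$ as before. Label $u$ by choosing each nonempty $\alpha$ with probability at least $\widehat A_u(\alpha)^2$ and taking a random element of it. If $\alpha=\pi_e^\oplus(\beta)$, then $e$ is satisfied with probability at least $1/|\beta|$. The claim now follows from (\ref{eq:par}).

Now let $\omega$ be random, and let $\nu\ge1/5$ be the probability of reaching Step~4. The number $(C_{v,\omega}(g_1)+C_{v,\omega}(g_2))/2$ equals the common value in Step~3 and vanishes in Step~4. Given $e,f,g,\omega$, its expectation is $w_\omega$. Making $p$ and $q$ independent changes the expectation of a function bounded by $1$ by at most $2/L$. Hence, with bars denoting means of copies,
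\[
\Prob(\text{accept})-\Prob(\text{reject})\le\Exp(w_\omega\bar a_i\bar b_{j*\omega})-\nu\,\frac{\|\bar a\|^2+\|\bar b\|^2}2+\frac2L.
\]
By Lemma~\ref{lem:pad} the first term is at most $\|\bar a\|\,\|\bar b\|/5$. So the right-hand side is at most $2/L$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:five}. All random choices of the test can be made in advance, by a uniform choice among $N=ML(L-1)$ possibilities. Here $M$ is polynomial in the size of the label cover instance and does not depend on $L$. Each possibility defines a decision tree of depth at most five. By omitting repeated queries and then reading dummy variables, we make it a complete tree of depth $r$ with distinct variables on every path.

Every run ends by checking the product of two distinct variables that have not been read before. Hence exactly $2^{r-1}$ leaves reject. For each rejecting leaf take the clause that is falsified exactly by the assignments reaching it. This gives a formula $F$ with $m=2^{r-1}N$ clauses, and an assignment falsifies one clause for each tree that rejects it.

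In the \textsc{Yes} case $F$ is satisfiable, by Lemma~\ref{lem:complete}. In the \textsc{No} case $\ex(F)\le N/L\le ML$, by Lemma~\ref{lem:sound}. For $L=(4M)^{\lceil1/\ep\rceil}$ this is at most $m^{1/2+\ep}$. This proves Theorem~\ref{thm:five}.

\begin{corollary}\label{cor:ratio}
For $r\ge5$, \textsc{Max-$r$-Sat} has a polynomial-time approximation with ratio $1-2^{-r}+\Omega(m^{-1/2})$. For every $\ep>0$ it is NP-hard to achieve the ratio $1-2^{-r}+m^{-1/2+\ep}$.
\end{corollary}
\begin{proof}
Hardness follows from Theorem~\ref{thm:five} with $\ep/2$. For the algorithm use Corollary~\ref{cor:alg}. If $\sat(F)\ge(1-2^{-r-1})m$, it finds excess $\Omega(\sqrt m)$. Otherwise any assignment with nonnegative excess beats the ratio $1-2^{-r}$ by a constant.
\end{proof}

\subsection{Clauses of Size Three}

The next theorem shows that for $r=3$ and $\ep<1/6$ we cannot take $\delta=0$ in Theorem~\ref{thm:main}, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Its second bound improves the fraction $7/8+\widetilde\Omega(n^{-3/4})$ obtained by Hsieh, Kothari, Pesenti and Trevisan~\cite{HKPT}. As they do, we treat the homogeneous parts of the objective separately. The random step below follows Khot and Naor~\cite{KN}, and the greedy step follows H{\aa}stad~\cite{Has00}.

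\begin{theorem}\label{thm:three}
Given a satisfiable $3$-CNF formula, one can find in randomized polynomial time an assignment whose excess is $\Omega(m^{2/3}/\log m)$ and $\Omega(m/(\sqrt n\log n))$.
\end{theorem}
\begin{proof}
We use the algorithm of Charikar and Wirth~\cite{CW}. Given a multilinear polynomial of degree at most two without constant term, it finds in randomized polynomial time an assignment with at least $1/\Lambda$ times the maximum value, where $\Lambda=O(\log n)$. (Linear terms are handled by multiplying them by a new variable.)

Regard literals as signed variables. Eight times the excess is
\[
X=\sum_{\{\ell_1,\ell_2,\ell_3\}\in F}\big(1-(1-\ell_1)(1-\ell_2)(1-\ell_3)\big)=X_1+X_2+X_3,
\]
where $X_d$ is homogeneous of degree $d$. Let $B$ be the maximum of $X_1+X_2$. Let $d_i$ be the number of clauses in which $x_i$ occurs, and put $\Delta=(\sum_id_i^2)^{1/2}$.

Fix a satisfying assignment $x^*$ for the analysis. Call a clause \emph{bad} if $\ell_1\ell_2\ell_3=-1$ at $x^*$. Each clause contributes $1-\ell_1\ell_2\ell_3$ to $(X_1+X_2)(x^*)$. So there are at most $B/2$ bad clauses, and $X_1(x^*)\ge-X_2(x^*)$. Evaluating at $x^*/2$ gives
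\begin{equation}\label{eq:B}
B\ge X_1(x^*)/2+X_2(x^*)/4\ge-X_2(x^*)/4.
\end{equation}
We run four procedures, round their outputs, and keep the best assignment.

First, find $z$ with $(X_1+X_2)(z)\ge B/\Lambda$. Since $8X(z/2)+X(-z)=3(X_1+X_2)(z)$, one of the points $z/2$ and $-z$ has $X\ge B/(3\Lambda)$.

Second, use Lemma~\ref{lem:moment} to obtain $X\ge\|X\|_2/54$.

Third, choose a random $\xi\in\{-1,1\}^n$, and let $Y(z)=X(\xi/2+z/2)$. The part of $Y$ of degree two is
\[
Y_2(z)=\frac14X_2(z)+\frac18\sum_i\xi_i\,\partial_iX_3(z).
\]
Find $z$ with $Y_2(z)\ge\max Y_2/\Lambda$. One of $Y(z)$ and $Y(-z)$ is then at least $X(\xi/2)+Y_2(x^*)/\Lambda$. The number $x_i^*\partial_iX_3(x^*)$ equals $d_i$ minus twice the number of bad clauses in which $x_i$ occurs. So the gradient of $X_3$ at $x^*$ has Euclidean norm at least $\Delta-3B$. By symmetry and the Paley--Zygmund inequality, $\sum_i\xi_i\partial_iX_3(x^*)\ge(\Delta-3B)/2$ with probability at least $3/32$. By Chebyshev's inequality, $X(\xi/2)<-5\|X\|_2$ with probability at most $1/25$. Using (\ref{eq:B}), with probability at least $1/20$ we obtain
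\[
X\ge\frac1\Lambda\Big(\frac{\Delta-3B}{16}-B\Big)-5\|X\|_2.
\]
This is $\Omega(\Delta/\Lambda)$ unless $B\ge\Delta/100$ or $\|X\|_2\ge\Delta/(200\Lambda)$, and in those cases the first or second procedure gives $\Omega(\Delta/\Lambda)$. Repetition makes the failure probability small. Since $\Delta\ge3m/\sqrt n$, the second bound of the theorem follows. As we may assume $n\le3m$, the first bound follows too, unless $\Delta\le m^{2/3}$ and $B\le m/4$.

The fourth procedure covers this remaining case. Let $D=2m^{1/3}$. Fix all variables with $d_i>D$, keeping the constant term of $X$ nonnegative. They occur in at most $\Delta^2/D\le m/2$ clauses. The cubic terms on the remaining variables come from the other clauses, and their value at $x^*$ is at least $m/2-B\ge m/4$. So the absolute values of their coefficients sum to at least $m/4$. Now repeatedly choose an inclusion-minimal nonconstant monomial of the current polynomial, and fix its variables so that its term is positive. Each step raises the constant term by at least $1$ and lowers the above sum by at most $3D$. We end with $X\ge m/(12D)=m^{2/3}/24$.
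\end{proof}

\section{Extension to Boolean Constraint Satisfaction Problems}\label{sec:csp}

Let $\Phi$ be a finite set of predicates $P:\{-1,1\}^{r(P)}\to\{0,1\}$ with $r(P)\le r$. A \emph{$\Phi$-instance} is a multiset of constraints, each of which applies a member of $\Phi$ to literals of distinct variables. The average is a tight lower bound for such instances~\cite{AGKSY}.

\subsection{Equations of Even Length}\label{sec:even}

We need one more hardness result for linear equations. For signs $x^1,\dots,x^L$ with mean $\bar x$, let $s_j(x)$ be the average of $x^{p_1}\cdots x^{p_j}$ over all $j$-tuples of distinct indices.

\begin{lemma}\label{lem:sym}
For every even $d\ge4$ there is a constant $C$ such that, for $L\ge2d$,
\[
|s_{d-3}(x)|\le C(|\bar x|+L^{-1/2})^{d-3}\qquad\text{and}\qquad s_d(x)\ge\bar x^d/2-CL^{-d/2}.
\]
\end{lemma}
\begin{proof}
We have $\bar xs_j=(1-j/L)s_{j+1}+(j/L)s_{j-1}$, that is,
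\[
s_{j+1}-\bar xs_j=\frac j{L-j}(\bar xs_j-s_{j-1}).
\]
Put $\rho=|\bar x|+L^{-1/2}$, so that $1/L\le\rho^2\le4$. Starting from $s_0=1$ and $s_1=\bar x$, induction gives $s_j=\bar x^j+O(\rho^{j-2}/L)$ and $s_j=O(\rho^j)$ for $j\le d$. For $j=d$, the error is at most $\bar x^d/2$ if $|\bar x|\sqrt L$ exceeds a suitable constant. Otherwise it is $O(L^{-d/2})$.
\end{proof}

\begin{theorem}\label{thm:even}
For all even $d\ge4$ and all $\delta,\ep>0$, the problem $\GL_{\{d\}}(\delta,\ep)$ is NP-hard.
\end{theorem}
\begin{proof}
Let $R=\lceil8/\delta\rceil$, and let $K$ be a constant that is large in terms of $R$ and $d$. Take a system of $M$ equations from Lemma~\ref{lem:hastad} with $\eta=K^{-4}\le\delta/2$. Add a variable $y$, and make $L$ copies of every variable. For each equation $z_iz_jz_k=\sigma$ include the following.
\begin{itemize}
\item For every ordered tuple of $d-3$ distinct copies of $y$, and every choice of one copy each of $z_i,z_j,z_k$, the equation saying that their product is $\sigma$, taken $R$ times.
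\item For each $x\in\{y,z_i,z_j,z_k\}$ and every ordered tuple of $d$ distinct copies of $x$, the equation saying that their product is $-1$.
\end{itemize}
Denote the numbers of equations in these two groups by $W$ and $4\lambda W$. For large $L$ we have $W=\Theta(L^d)$ and $1/(2R)\le\lambda\le1/R$. In the \textsc{Yes} case put $y=1$ and give every copy the value of its variable. At most an $\eta+4/R\le\delta$ fraction of the equations fail.

In the \textsc{No} case, let $q(z)=\Exp(\sigma z_iz_jz_k)$ and $N(z)=\Exp(z_i^d+z_j^d+z_k^d)$, with expectations over the original equations. We claim that
\begin{equation}\label{eq:ld}
|q(z)|\le(3/K)\,N(z)^{3/d}\qquad\text{for all real }z.
\end{equation}
Assume $N(z)=1$. The equations whose three variables have absolute value at most $K$ contribute at most $2\eta K^3=2/K$, since their contribution is the value of $q$ after all larger coordinates are set to zero. For every other equation, $|z_iz_jz_k|\le(z_i^d+z_j^d+z_k^d)/K$. This proves (\ref{eq:ld}).

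For any assignment to the copies, twice the excess divided by $MW$ equals
\[
s_{d-3}(y)\,q(\bar z)-\lambda\big(s_d(y)+\Exp(s_d(z_i)+s_d(z_j)+s_d(z_k))\big).
\]
Apply Lemma~\ref{lem:sym}, (\ref{eq:ld}) and the inequality $u^{d-3}v^3\le u^d+v^d$. For a constant $C'$ depending only on $d$, this expression is at most
\[
\frac{C'}K\big(\bar y^d+N(\bar z)+L^{-d/2}\big)-\frac\lambda2\big(\bar y^d+N(\bar z)\big)+4\lambda CL^{-d/2}.
\]
If $K\ge4RC'$, this is at most $O(L^{-d/2})$. So the excess is at most $O(ML^{d/2})$, while $m=\Theta(ML^d)$. It remains to take for $L$ a sufficiently large fixed power of $2M$.
\end{proof}

\subsection{When the Square Root Is Optimal}

Let $D(\Phi)$ be the set of all sizes $|S|\ge1$ such that $\widehat P(S)\ne0$ for some $P\in\Phi$. Equations of these lengths can be simulated by constraints. Indeed, let $S\ne\emptyset$, $\widehat P(S)\ne0$ and $\sigma\in\{-1,1\}$. Let $s$ be a uniformly random sign vector subject to $\prod_{i\in S}s_i=\sigma\operatorname{sgn}\widehat P(S)$. Then
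\begin{equation}\label{eq:gadget}
\Exp_s\,P(s_1x_1,s_2x_2,\dots)=\widehat P(\emptyset)+|\widehat P(S)|\,\sigma\prod_{i\in S}x_i.
\end{equation}
The positions outside $S$ can be filled with dummy variables.

\begin{theorem}\label{thm:dich}
Let $\Phi$ be a finite set of predicates of arity at most $r$.
\begin{enumerate}
\item[\rm(a)] Suppose $D(\Phi)$ contains an even number and a number at least $3$, possibly the same one. Then there is $c>0$ such that for every $\ep>0$ it is NP-hard to distinguish $\Phi$-instances with $\ex(F)\ge cm$ from those with $\ex(F)\le m^{1/2+\ep}$.
\item[\rm(b)] If all members of $D(\Phi)$ are odd, then $\ex(F)$ can be approximated in polynomial time within a factor $O(m^{1/2-1/(2r)})$.
\item[\rm(c)] If $D(\Phi)\subseteq\{1,2\}$, then $\ex(F)$ can be approximated in randomized polynomial time within a factor $O(\log m)$.
\end{enumerate}
\end{theorem}
\begin{proof}
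(a) If $D(\Phi)$ contains an even $d\ge4$, start from Theorem~\ref{thm:even} with $\delta=1/4$ and $\ep/2$. Otherwise it contains $2$ and an odd $d\ge3$. In that case start from the system $F_L$ of Theorem~\ref{thm:main} with the same parameters, and multiply all its three-variable equations by the same $d-3$ new variables. Changing the sign of their product has the same effect as negating all uncopied variables, so the optimum is unchanged.

In both cases replace each equation by the constraints in (\ref{eq:gadget}). Fourier coefficients of predicates are rational. So, by repeating these constraints a bounded number of times, we can make the excess of every assignment a fixed positive multiple of its excess in the system. This proves (a).

(b) The argument is a variant of one of Barak et al.~\cite{Barak}. The excess is an odd polynomial $X=\sum_Ic_I\prod_{i\in I}x_i$ with $N\le2^rm$ monomials. Put $W=\sum_i(\sum_{I\ni i}c_I^2)^{1/2}$. Call a variable frequent if it lies in more than $N^{1-1/r}$ monomials. There are at most $rN^{1/r}$ frequent variables. Assign each monomial to one of its variables, choosing one that is not frequent whenever possible. Each variable receives $O(N^{1-1/r})$ monomials, so the Cauchy--Schwarz inequality gives
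\[
\ex(F)\le\sum_I|c_I|=O(m^{1/2-1/(2r)})\,W.
\]

It remains to find excess $\Omega(W)$. By Lemma~\ref{lem:moment}, a $4r$-wise independent sample space of polynomial size contains a point $\xi$ with $\sum_i|\partial_iX(\xi/2)|\ge6^{-r}W$. Let $s$ be the vector of signs of these derivatives. The polynomial $\varphi(\tau)=X(\xi/2+\tau s/2)$ has degree at most $r$, and $\varphi'(0)\ge6^{-r}W/2$. By interpolation, $|\varphi(\tau)|=\Omega(W)$ for some $\tau\in\{0,1/r,\dots,1\}$. Since $X$ is odd, we may negate the corresponding point if necessary, and then round it.

(c) This is the algorithm of Charikar and Wirth~\cite{CW}.
\end{proof}

\subsection{Almost All Predicates}

Finally we show that polynomially small error, on almost satisfiable instances, is typical. A subgroup $H$ of $\{-1,1\}^r$ is \emph{pairwise independent} if any two coordinates of a random element of $H$ are uniform and independent. An \emph{$H$-system} has disjoint variable sets $V_1,\dots,V_r$ and constraints of the form $(\sigma_1x_{i_1},\dots,\sigma_rx_{i_r})\in H$, where $i_l\in V_l$ and $\sigma_l\in\{-1,1\}$.

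\begin{lemma}[Chan~\cite{Chan}]\label{lem:chan}
Let $r\ge3$, let $H$ be a proper pairwise independent subgroup, and let $\eta>0$. It is NP-hard to distinguish $H$-systems in which a $1-\eta$ fraction of the constraints can be satisfied from those in which at most a $(1+\eta)|H|/2^r$ fraction can.
\end{lemma}

\begin{theorem}\label{thm:most}
Let $r\ge3$. Suppose $P:\{-1,1\}^r\to\{0,1\}$ equals $1$ on a coset of a pairwise independent subgroup, and $\widehat P(S_0)\ne0$ for some $S_0$ of size two. Then for all $\delta,\ep>0$ it is NP-hard to distinguish $\{P\}$-instances with $\sat(F)\ge(1-\delta)m$ from those with $\ex(F)\le n^{-1+\ep}m$.
\end{theorem}
\begin{proof}
After negating some arguments we may assume that $P=1$ on the subgroup $H$ itself. We may also assume that $\delta$ is rational. Put $\kappa=|\widehat P(S_0)|$ and $\theta=\delta\kappa/(2^{r+1}r)$. Take $t$ and $\eta\le\delta/2$ as in Lemma~\ref{lem:pad}, and an $H$-system from Lemma~\ref{lem:chan}.

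Let $\mathcal D$ be the family of nonempty sets $S$ with $\prod_{l\in S}h_l=1$ for all $h\in H$. Its members have size at least three. With expectations over the constraints, put
\[
q_S(x)=\Exp\prod_{l\in S}\sigma_lx_{i_l},\qquad\|x\|_{(l)}^2=\Exp(x_{i_l}^2).
\]
The satisfied fraction is $(1+\sum_{S\in\mathcal D}q_S(x))|H|/2^r$. In the \textsc{No} case, multiply the variables of each $V_l$ by a sign $s_l$. This shows that $\eta-\sum_{S\in\mathcal D}q_S(x)\prod_{l\in S}s_l$ is a nonnegative function of $s$. Its Fourier coefficients are bounded by its mean, so
\begin{equation}\label{eq:abs}
|q_S(x)|\le\eta\qquad\text{for all }S\in\mathcal D\text{ and all }x\text{ in the solid cube}.
\end{equation}

We modify the system once for each pair $j<k$ of positions. Choose $h\in H$ with $h_j=1$ and $h_k=-1$, and take a pad $\omega$ for the variable $i_k$. Replace $i_k$ by $i_k*\omega$. Replace $i_l$ by the pair $(i_l,\omega)$ in every other position with $h_l=-1$, and leave the remaining positions unchanged. Extending an assignment as in Lemma~\ref{lem:cubic} multiplies the vector of each constraint by $h$ or by the identity. So the \textsc{Yes} case is preserved.

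For fixed $\omega$, an assignment to the new system induces one to the old system. Hence (\ref{eq:abs}) is preserved. Applying Lemma~\ref{lem:pad} to positions $j$ and $k$, with all other factors of $q_S$ included in $w_\omega$, we obtain on the solid cube
\begin{equation}\label{eq:rel}
|q_S(x)|\le\theta\,\|x\|_{(j)}\|x\|_{(k)}\qquad\text{whenever }j,k\in S\in\mathcal D.
\end{equation}
Later modifications preserve (\ref{eq:rel}), by conditioning on their pads and using the Cauchy--Schwarz inequality. So in the end it holds for all pairs.

Make $L$ copies of every variable. We describe $F$ as a distribution on constraints, which can be realized by a multiset of polynomial size. With probability $1-\delta/2$, choose a constraint of the system and an element $h\in H$, and apply $P$ to random copies of the literals $h_l\sigma_lx_{i_l}$. With probability $\delta/2$, choose a random variable $x$ of a random constraint and indices $p\ne q$, and simulate $x^px^q=-1$ by (\ref{eq:gadget}).

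In the \textsc{Yes} case a fraction $(1-\delta/2)(1-\eta)\ge1-\delta$ can be satisfied. In the \textsc{No} case put $N=\sum_l\|\bar x\|_{(l)}^2$. By (\ref{eq:rel}), the excess divided by $m$ is at most
\[
\sum_{S\in\mathcal D}|\widehat P(S)\,q_S(\bar x)|-\frac{\delta\kappa}2\Big(\frac Nr-\frac2L\Big)\le\Big(2^r\theta-\frac{\delta\kappa}{2r}\Big)N+\frac1L=\frac1L.
\]
This is at most $n^{-1+\ep}$ if $L$ is a large enough fixed power of the size of the system.
\end{proof}

H{\aa}stad~\cite{Has09} showed that, with probability tending to $1$ as $r\to\infty$, a uniformly random predicate equals $1$ on a coset of a pairwise independent subgroup (see also~\cite{Chan}). Its coefficient $\widehat P(\{1,2\})$ is also nonzero with probability tending to $1$. Hence Theorem~\ref{thm:most} applies to almost all predicates.

\section{Discussions}\label{sec:disc}

Our bounds are one-sided. On a \textsc{No}-instance no assignment is far above the average, but some assignments are below it by $\Omega(m)$. This is why a PCP with constant error suffices. It is also why the method does not apply to equations with exactly three variables, where negating an assignment negates its excess. For such equations Theorem~\ref{thm:dich}(b) shows that the square root is not optimal, and we do not know whether some polynomial factor is NP-hard.

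For satisfiable formulas we have determined the exponent of the second-order term when $r\ge5$. We have not determined it for $r=4$, and for $r=3$ we have shown only that it is at least $2/3$.

\end{document}
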